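\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{Faithful symplectic monodromy for Enriques and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of the moduli space of marked Enriques surfaces embeds in the symplectic mapping class group, for every K\"ahler class that vanishes on no $(-2)$-class. The same holds for K3 surfaces whose lattice of zero-area classes has signature $(2,t)$, $t\ge1$, and contains no $A_2$.
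\end{abstract}

\maketitle

\section{Introduction}

Seidel \cite{Se1} discovered that the square of a Dehn twist, which is smoothly isotopic to the identity, is often non-trivial in the symplectic mapping class group. Smirnov \cite{Sm1} reproved this for quartic surfaces by gauge theory. That square is the monodromy of one small loop in a moduli space. The question behind these results is whether symplectic monodromy detects \emph{every} loop.

Let $(X,\omega)$ be a K3 surface with a K\"ahler form of class $\kappa$. Put
\[
N=\{v\in H^2(X;\ZZ)\mid v\cdot\kappa=0\},\qquad R=\{\delta\in N\mid \delta^2=-2\},
\]
and call the elements of $R$ roots. Suppose that $N$ has signature $(2,t)$ with $t\ge1$. Let $D$ be the space of positive planes in $N_\RR$, and let $D^\circ=D^\circ(N)$ be the complement of the walls $\delta^\perp$, $\delta\in R$. By the Torelli theorem, $D^\circ$ parametrizes marked K3 surfaces on which $\kappa$ is K\"ahler. Let $\Gamma$ be the group of isometries of $H^2(X;\ZZ)$ that fix $N^\perp$ pointwise and preserve the orientation of positive planes in $N_\RR$. Moser's theorem gives the monodromy homomorphism
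\[
\mu\colon \pi_1^{\rm orb}(D^\circ/\Gamma)\to\pi_0\Symp(X,\omega);
\]
see \cite[\S3]{SS}. Two examples, both with $t=1$, have been understood through mirror symmetry and the theorem of Bayer and Bridgeland \cite{BB}.

\begin{thm}[Sheridan--Smith, \cite{SS}]
If $X$ is the mirror quartic or the mirror double plane, with an ambient-irrational K\"ahler form, then $\mu$ is split injective.
\end{thm}

The gauge-theoretic invariants of \cite{Sm2,ME} apply to many more K\"ahler classes, but they take values in abelian groups. We prove injectivity for arbitrary $t$, under the condition
\begin{equation}\label{eq:star}
\delta\cdot\delta'\neq\pm1\quad\text{for all }\delta,\delta'\in R.
\end{equation}

\begin{thm}\label{t:K3}
If $N$ has signature $(2,t)$, $t\ge 1$, and satisfies \eqref{eq:star}, then $\mu$ is injective.
\end{thm}

Condition \eqref{eq:star} is automatic for $t=1$. It also holds for the Enriques lattice $N_E=U\oplus U(2)\oplus E_8(2)$, of signature $(2,10)$, and $D^\circ(N_E)$ is the period space of marked Enriques surfaces.

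\begin{thm}\label{t:Enr}
Let $(Y,\omega)$ be an Enriques surface with a K\"ahler form whose integral over every class of square $-2$ is non-zero. Then the monodromy
\[
\pi_1(D^\circ(N_E))\to\pi_0\Symp(Y,\omega)
\]
is injective.
\end{thm}

The hypothesis says that $[\omega]$ lies in the interior of a Weyl chamber. So Theorem~\ref{t:Enr} covers an open dense set of K\"ahler classes, ample classes among them.

There is also a consequence for all K3 surfaces. For any K\"ahler class $\kappa$, let $D^\circ(\kappa)$ be the space of positive planes in $\kappa^\perp\subset H^2(X;\RR)$ that are orthogonal to no root. Let $G\subset\pi_0\Symp(X,\omega)$ be the image of $\pi_1(D^\circ(\kappa))$.

\begin{thm}\label{t:all}
Let $N_0\subset N$ be a primitive sublattice of signature $(2,t)$, $t\ge1$, that satisfies \eqref{eq:star}. Then $G$ surjects onto $\pi_1(D^\circ(N_0))$. In particular, for every polarized K3 surface, $G$ surjects onto a free group of infinite rank.
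\end{thm}

\begin{remark}
When $\kappa$ is integral, for instance on the quartic, $N$ contains $E_8$ and \eqref{eq:star} fails. We do not prove that $\mu$ is injective in that case. By mirror symmetry \cite{HK}, that problem is the counterpart of Bridgeland's conjecture \cite{Br} in Picard rank $19$. We also make no claim that $\mu$ splits.
\end{remark}

Here is the idea of the proof. At each point of the universal cover of $D^\circ$, a given vanishing sphere breaks up, in the Fukaya category, into special Lagrangian spheres. Their total area is its mass. A loop with trivial monodromy preserves all masses. But masses are convex along the geodesics of the completed universal cover, and in any direction some mass increases. Mirror symmetry is not used.

The decomposition is the one predicted by Thomas--Yau and Joyce \cite{TY,Jo}; see \cite{St} for related results on spheres in K3 surfaces. Its construction borrows the treatment of spherical factors from \cite{HMS,BB}. On the algebraic side, Fan, Lee and Li \cite{FLL} have given a criterion for contractibility of K3 stability manifolds in terms of geodesic convexity of mass, and have announced a proof of that convexity. Their criterion is the closest relative of our last step. We use none of their results.

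\section{Special Lagrangian spheres}\label{s:slag}

In Sections \ref{s:slag}--\ref{s:convex}, $N$ has signature $(2,t)$ with $t\geq1$, and $R\neq\emptyset$. The group $O(N)$ is a lattice in $O(2,t)$. By Borel density, $R$ is infinite. A lattice acts minimally on the projective null cone \cite[Lem.~8.5]{Mo}, so
\begin{equation}\label{eq:dense}
\text{every null line of $N_\RR$ is a limit of lines spanned by roots.}
\end{equation}
In particular, $R$ spans $N_\RR$.

Let $P\subset N_\CC$ be the set of $Z=x+iy$ such that $x,y$ span a positive plane and $(x,y,\kappa)$ is oriented like $(\re\Omega,\im\Omega,\omega)$, for a holomorphic volume form $\Omega$. Write $Z(v)=Z\cdot v$. Let $P^\circ$ be the complement of the walls, and $\widetilde P$ its universal cover. Points of $\widetilde P$ are denoted by $\sigma,\sigma'$, and their images by $Z,Z'$. The rotations $Z\mapsto e^{i\pi s}Z$ lift to an action of $\RR$ on $\widetilde P$.

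For $Z$ in a compact subset of $P$, only finitely many roots have $|Z(\delta)|$ below a given bound. For $Z$ in a compact set that misses $\delta^\perp$, we have
\begin{equation}\label{eq:support}
\|\delta\|\le C\,|Z(\delta)|,
\end{equation}
where $C$ depends on the compact set but not on $\delta$.

Give the K3 surface over $Z\in P^\circ$ its Ricci-flat K\"ahler form of class $\kappa$. The harmonic $2$-form of class $Z$ vanishes on no Lagrangian plane. So it defines gradings and real-valued phases, which we measure in units of $\pi$. Parallel transport in $\widetilde P$ identifies all fibres with $(X,\omega)$, up to graded symplectic isotopy. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The split-closed derived Fukaya category of $(X,\omega)$, over the algebraically closed Novikov field, has finite-dimensional morphism spaces and a duality $\Hom^n(A,B)\cong\Hom^{2-n}(B,A)^*$. A graded Lagrangian sphere defines a spherical object, invariant under Lagrangian isotopy, and $\chi(A,B)=-[A]\cdot[B]$ for spheres. See \cite{Se2,SS}.
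\item[(F2)] For Lagrangian spheres $L,S$ there is an exact triangle $\Hom^*(L,S)\otimes L\to S\to\tau_LS$. See \cite{Se2,Oh}.
\item[(F3)] If $S,S'$ are special Lagrangian, of phases $\phi,\phi'$, and $\Hom^n(S,S')\ne0$, then $0\le n+\phi'-\phi\le2$. See \cite{TY,Jo}.
\item[(F4)] Let $s_\alpha$ be the reflection in a root $\alpha$. Take a path from $Z$ to $s_\alpha Z$ that makes half a turn about the wall $\alpha^\perp$, and close it up by the isomorphism of K3 surfaces that induces $s_\alpha$. Its monodromy is $\tau_L^{\pm1}$ for a Lagrangian sphere $L$. See \cite{Se1} and \cite[\S3]{SS}.
\end{enumerate}
Since $R$ spans $N_\RR$, the formula for $\chi$ shows that the class $[A]\in N$ is well defined and additive on the triangulated category generated by spheres.

A graded special Lagrangian sphere in the fibre over $\sigma$ will be called \emph{$\sigma$-stable}. Put
\[
R_\phi(\sigma)=\{\delta\in R\mid Z(\delta)\in\RR_{>0}\,e^{i\pi\phi}\}.
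\]
Call $\delta\in R_\phi$ \emph{simple} if it is not a sum of two or more elements of $R_\phi$.

\begin{lem}\label{l:stable}
\leavevmode
\begin{enumerate}
\item The $\sigma$-stable objects of phase $\phi$ correspond bijectively to the simple roots in $R_\phi$. Distinct simple roots have non-negative product, and every element of $R_\phi$ is a sum of simple roots.
\item If $\beta\in R_\phi$ is not simple, then $\alpha\cdot\beta<0$ for some simple $\alpha\in R_\phi$. The reflection $s_\alpha$ permutes $R_\phi-\{\alpha\}$.
\item A $\sigma$-stable object stays stable near $\sigma$, and along any path on which its class stays simple.
\item If $S\not\cong S'$ are stable of the same phase, then $\Hom^n(S,S')=0$ for $n\ne1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $\phi=0$. Rotate the hyperk\"ahler structure so that $\kappa$ and $y$ span the period plane. Special Lagrangians of phase $0$ become holomorphic curves. By Riemann--Roch, the effective $(-2)$-classes are the elements of $R_0$.

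A smooth rational curve is the only effective divisor in its class, so that class is simple. Any other $\beta\in R_0$ meets one of its own components $\alpha$ negatively. This component is a smooth rational curve, and $s_\alpha\beta$ is effective of smaller area. Induction on area gives (1) and (2).

A $(-2)$-curve survives any small deformation in which its class keeps type $(1,1)$. This gives (3).

For (4), the classes $[S]$ and $[S']$ are linearly independent. So a small change of $\sigma$ puts the two phases in either order. Now apply (F3).
\end{proof}

Let $\cA_\phi(\sigma)$ be the extension closure of the $\sigma$-stable objects of phase $\phi$. By (F3) and Lemma~\ref{l:stable}(4), it is an abelian category of finite length with these simple objects. It is the heart of a bounded $t$-structure on the triangulated category that they generate.

By \eqref{eq:support}, every $Z'$ near $Z$ is a stability function on $\cA_\phi(\sigma)$, with phases near $\phi$. We call the resulting notion \emph{$Z'$-stability}. An object $A$ is \emph{rigid} if $\Hom^1(A,A)=0$.

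\begin{lem}[Mukai; cf.\ \cite{HMS}]\label{l:mukai}
A rigid object of $\cA_\phi(\sigma)$ has a filtration by $Z'$-stable spherical objects of non-increasing phases.
\end{lem}

\begin{proof}
Let $0\to U\to A\to Q\to0$ be exact, with $\Hom(U,Q)=0$. By duality, $\Hom^2(Q,U)=0$. The long exact sequences then show that $U$ and $Q$ are rigid if $A$ is.

Apply this first to the Harder--Narasimhan filtration. Then, in each semistable factor, apply it to the largest subobject $U$ that is an iterated extension of one stable object $B$, and repeat with the quotient. As $U$ is rigid, $\chi(U,U)>0$. So the even number $\chi(B,B)=2-\dim\Hom^1(B,B)$ is positive, and $B$ is spherical.
\end{proof}

\section{Filtrations and mass}\label{s:filt}

The next lemma says that, near any point, geometric and algebraic stability agree.

\begin{lem}\label{l:local}
Let $\beta\in R_\phi(\sigma)$. The following hold for all $\sigma'$ in a neighbourhood of $\sigma$.
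\begin{enumerate}
\item[(a)] If $\beta$ is simple at $\sigma'$, then the $\sigma'$-stable object $L_\beta$ of class $\beta$ and phase near $\phi$ lies in $\cA_\phi(\sigma)$.
\item[(b)] Every $Z'$-stable spherical object $B\in\cA_\phi(\sigma)$ of class $\beta$ is $\sigma'$-stable.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\phi=0$ and argue by induction on $x\cdot\beta$. Only finitely many roots are involved.

(a) If $\beta$ is simple at $\sigma$, use Lemma~\ref{l:stable}(3). Otherwise choose a simple $\alpha\in R_0$ with $\alpha\cdot\beta<0$. Let $S$ be its stable object, and put $\beta_1=s_\alpha\beta\in R_0$. After a small rotation and perturbation of $\sigma'$, which do not change $L_\beta$, we may assume that $\pm\beta$ are the only roots orthogonal to $y'$.

Consider the segment $x_s=x+s\alpha$, $0\le s\le x\cdot\alpha$, from $x$ to $s_\alpha x$. The points $x_s+iy$ lie in $P$. By Lemma~\ref{l:stable}, $x_s$ is positive on $R_0-\{\alpha\}$. So these points meet only the wall $\alpha^\perp$, and only at the midpoint. For $y'$ near $y$, the path
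\begin{equation}\label{eq:path}
x+iy\ \to\ x+iy'\ \to\ s_\alpha x+iy'\ \to\ s_\alpha x+iy
\end{equation}
therefore makes half a turn about $\alpha^\perp$. By (F4), its monodromy is some $\tau_L^{\pm1}$.

The root $\alpha$ is simple all along \eqref{eq:path}. Near the midpoint, this is because $|Z(\alpha)|$ is smaller than $|Z(\delta)|$ for all roots $\delta\neq\pm\alpha$. Elsewhere it follows from Lemma~\ref{l:stable}(3) and compactness. Hence $\tau_LS\cong S[k]$, where $k$ is odd because $s_\alpha\alpha=-\alpha$. Since $\Hom^k(S,S)=0$, the triangle (F2) makes $S$ a summand of a sum of shifts of $L$. So $L$ is a shift of $S$.

The root $\beta$ stays simple as we move from $x'+iy'$ to $x+iy'$, and then along the middle segment of \eqref{eq:path}, since no other root has the same phase. The isomorphism inducing $s_\alpha$ then carries $L_\beta$ to the stable sphere $L_{\beta_1}$ over $x+is_\alpha y'$. This point is near $Z$, because $s_\alpha y=y$. By induction, $L_{\beta_1}\in\cA_0(\sigma)$.

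So, by (F2), $L_\beta$ lies in the triangulated category generated by the $\sigma$-stable objects $S_j$ of phase $0$ with $x\cdot[S_j]\le x\cdot\beta$. These are also $\sigma'$-stable, with phases near $0$. By (F3), there are no morphisms of negative degree between $L_\beta$ and the $S_j$, in either direction. Thus $L_\beta$ lies in the heart $\cA_0(\sigma)$.

(b) Suppose first that $\beta$ is simple at $\sigma'$. If $L_\beta$ were not $Z'$-stable, Lemma~\ref{l:mukai} would give a proper $Z'$-stable spherical subobject of greater or equal phase. That subobject is $\sigma'$-stable by induction, which contradicts (F3) or Lemma~\ref{l:stable}(4). So $L_\beta$ is $Z'$-stable. As $\chi(B,L_\beta)=2$, duality gives a non-zero morphism between $B$ and $L_\beta$ in one direction. Hence $B\cong L_\beta$.

Now suppose that $\beta$ is not simple at $\sigma'$. Then there is a $\sigma'$-stable $C$, of the same phase as $B$, with $\chi(B,C)>0$. At a generic point near $\sigma'$, the root $\beta$ is simple, and both $B$ and $C$ are stable by the first case. Their phases can be put in either order. By (F3), $\Hom^*(B,C)$ is concentrated in degree $1$, so $\chi(B,C)\le0$. This is a contradiction.
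\end{proof}

From now on, $E$ denotes a sphere that is stable at some point of $\widetilde P$.

\begin{prop}\label{p:HN}
For every $\sigma\in\widetilde P$, the object $E$ has a unique filtration with non-zero factors $A_j\in\cA_{\phi_j}(\sigma)$, where $\phi_1>\dots>\phi_l$. For $\sigma'$ near $\sigma$, the filtration at $\sigma'$ is obtained by taking the Harder--Narasimhan filtration of each $A_j$ with respect to $Z'$.
\end{prop}

We write $E_{\ge\psi}\to E$ for the part with phases $\ge\psi$. The simple constituents of the $A_j$ are the \emph{stable factors} of $E$. The \emph{mass} of $E$ is
\[
m_E(\sigma)=\sum\nolimits_j|Z(A_j)|.
\]

\begin{proof}
Uniqueness follows from (F3). We show that the set of $\sigma$ where a filtration exists is open, and closed along paths.

Suppose a filtration exists at $\sigma$. There is a spectral sequence from $\bigoplus\Hom^n(A_i,A_j)$ to $\Hom^*(E,E)$. Give $\Hom^n(A_i,A_j)$ the real degree $n+\phi_j-\phi_i$. By (F3), all real degrees lie in $[0,2]$, and every differential raises real degree by more than $1$. So the groups $\Hom^1(A_j,A_j)$, of real degree $1$, survive. Hence each $A_j$ is rigid. Lemmas \ref{l:mukai} and \ref{l:local}(b) now give the filtration at nearby $\sigma'$, in the form stated.

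The new phases differ from the old by $O(\|Z'-Z\|)$. Therefore
\[
m_E(\sigma')=\sum\nolimits_j|Z'(A_j)|+O(\|Z'-Z\|^2).
\]
So $m_E$ is differentiable, and
\begin{equation}\label{eq:dm}
dm_E=\re\sum\nolimits_B e^{-i\pi\phi(B)}\,dZ(B),
\end{equation}
where $B$ runs over the stable factors, with multiplicity.

Let $\sigma_s$, $0\le s\le1$, be a smooth path, and suppose that filtrations exist for $s<1$. By \eqref{eq:dm} and \eqref{eq:support}, we have $|\dot m_E|\le Cm_E$, so the mass stays bounded. Hence the classes of the stable factors range over a finite set. By Lemma~\ref{l:local}(a), for $s$ near $1$ each stable factor lies in some $\cA_\phi(\sigma_1)$, and these $\phi$ are non-increasing along the filtration. Grouping equal phases gives a filtration at $\sigma_1$.
\end{proof}

Let $\widetilde D$ be the universal cover of $D^\circ$. Restrict $m_E$ to the points with $x^2=y^2=1$ and $x\cdot y=0$. It is invariant under rotation, so it descends to $\widetilde D$. We give $D$ its symmetric metric.

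\begin{lem}\label{l:convex}
The function $m_E$ is convex along geodesics of $\widetilde D$.
\end{lem}

\begin{proof}
Let $A\in\cA_\phi(\sigma)$ and let $Z'$ be near $Z$. Put $\ell_\theta=\im(e^{-i\pi\theta}Z')$. For $|\theta-\phi|<\frac12$, the sum of $|\ell_\theta|$ over the Harder--Narasimhan factors of $A$ equals
\[
2\max_{U\subset A}\ell_\theta(U)-\ell_\theta(A).
\]
This is convex in $Z'$. Its integral over $\theta$ is $2/\pi$ times the mass of $A$. So $m_E$ is locally a convex function of $Z$.

After a constant rotation, a geodesic of $D$ lifts to an orthonormal pair $x_s+iy_s$ with $\ddot x=a^2x$ and $\ddot y=b^2y$, for constants $a,b$. For small $h$, convexity in $Z$ gives
\[
\tfrac12\bigl(m_E(Z_{s+h})+m_E(Z_{s-h})\bigr)\ge m_E\bigl(\cosh(ah)\,x_s+i\cosh(bh)\,y_s\bigr)\ge m_E(Z_s).
\]
The last inequality holds because rescaling $x$ and $y$ changes neither the stable objects nor the order of their phases.
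\end{proof}

\section{Crossing the walls}\label{s:convex}

Now assume \eqref{eq:star}. If two distinct walls meet in $D$, their roots span a negative definite lattice, and hence are orthogonal. So the following theorem applies.

\begin{thm}[Allcock \cite{Al}; see also \cite{ACT}]
Let $D$ be a complete, simply connected Riemannian manifold of non-positive curvature. Remove a locally finite family of complete totally geodesic submanifolds of codimension two, mutually orthogonal where they meet. Then the metric completion of the universal cover of the complement is $\mathrm{CAT}(0)$.
\end{thm}

Let $\widehat D$ be the completion of $\widetilde D$. Any two of its points are joined by a geodesic.

Let $p\in\widehat D$ lie over a normalized $Z_0$, and let $\delta_1^\perp,\dots,\delta_k^\perp$ be the walls through $Z_0$. Write a tangent vector to $D$ at $Z_0$ as
\begin{equation}\label{eq:dir}
\dot Z=u-\tfrac12\sum\nolimits_i r_ie^{i\pi\varphi_i}\delta_i,\qquad u\perp\delta_1,\dots,\delta_k,\quad r_i\ge0,
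\end{equation}
so that $\dot Z(\delta_i)=r_ie^{i\pi\varphi_i}$. In exponential coordinates, a small ball around $p$ is a union of geodesic rays. They are labelled by $(u,r_i,\varphi_i)$, now with $\varphi_i\in\RR$. The tangent cone at $p$ is the product of a Euclidean space and $k$ cones of infinite angle. So two unit-speed rays from $p$ can form a geodesic only if
\begin{equation}\label{eq:opp}
u'=-u,\qquad r'_i=r_i,\qquad |\varphi'_i-\varphi_i|\ge1\ \text{ whenever } r_i>0.
\end{equation}
It follows that a geodesic starting in $\widetilde D$ meets $\widehat D-\widetilde D$ at finitely many points, and that all $r_i$ are positive at each of them.

\begin{prop}\label{p:convex}
Along a geodesic of $\widehat D$ with endpoints in $\widetilde D$, the mass $m_E$ extends to a continuous convex function.
\end{prop}

\begin{proof}
Let $\sigma_s$ and $\sigma'_s$, $s>0$, be two rays from $p$ that satisfy \eqref{eq:opp}, with all $r_i>0$. Put $m(s)=m_E(\sigma_s)$ and $m'(s)=m_E(\sigma'_s)$. By Lemma~\ref{l:convex}, it is enough to show that these have the same limit as $s\to0$, and that
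\begin{equation}\label{eq:goal}
\liminf_{s\to0}\ \tfrac{d}{ds}(m+m')\ge0.
\end{equation}

Choose a small polydisc $\cU\subset P$ around $Z_0$, in linear coordinates that include the $Z(\delta_i)$. Lift both rays to one component $\widetilde\cU\subset\widetilde P$ of the preimage of $\cU$. This component is the universal cover of $\cU\cap P^\circ$.

Call the roots $\pm\delta_i$ \emph{light} and all others \emph{heavy}, and use the same words for stable objects. The light roots are simple throughout $\widetilde\cU$. So there are fixed spheres $S_i$, of class $\delta_i$, that are stable on all of $\widetilde\cU$. Their phases $\phi(S_i)$ are the angular coordinates on $\widetilde\cU$. They tend to $\varphi_i$ and $\varphi_i'$ along the two rays. By Lemma~\ref{l:stable}(4) and $\delta_i\cdot\delta_j=0$, we have $\Hom^*(S_i,S_j)=0$ for $i\ne j$.

\smallskip
\emph{Step 1: the heavy factors.}
Heavy roots satisfy \eqref{eq:support} uniformly on $\cU$, while $|Z_s(\delta_i)|$ increases with $s$. So \eqref{eq:dm} gives $\dot m\ge-Cm$. Hence $m(s)\le M$ for some $M$ and all small $s$.

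Shrink $\cU$ so that two conditions hold.
\begin{itemize}
\item $|Z(\delta)-Z_0(\delta)|\le\frac1{10}|Z_0(\delta)|$ for all $Z\in\cU$ and all heavy $\delta$.
\item If two heavy roots with $|Z_0|\le4M$ have the same argument somewhere on $\cU$, then they have the same argument at $Z_0$.
\end{itemize}
A heavy stable object $B$ then has a \emph{limit phase}: the lift of $\frac1\pi\arg Z_0(B)$ nearest to $\phi(B)$. For $\sigma\in\widetilde\cU$ and $\theta\in\RR$, add the classes of the heavy stable factors of $E$ with limit phase $\theta$. Project the sum orthogonally to the complement of the $\delta_i$, and call the result $e_\theta(\sigma)$. Put $M(\sigma)=\sum_\theta|Z_0(e_\theta(\sigma))|$.

We claim that the $e_\theta$ are constant on $\widetilde\cU$. Let $\tilde\sigma$ be close to $\sigma$. By Proposition~\ref{p:HN}, each stable factor $B$ at $\tilde\sigma$ is an iterated extension of stable factors at $\sigma$ that have a common phase. If $B$ is light, it is its own only constituent. If $B$ is heavy, it has a heavy constituent.

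Suppose that $M(\sigma)\le2M$ or $M(\tilde\sigma)\le2M$. Then the heavy constituents of $B$ have $|Z_0|\le4M$. So they share one limit phase, which is also that of $B$. Hence $e_\theta(\tilde\sigma)=e_\theta(\sigma)$ for all $\theta$. The set $\{M(\sigma)\le2M\}$ is therefore open and closed. It meets the first ray, and the claim follows.

So the heavy factors are bounded in number and in class. As $Z\to Z_0$, their phases approach the finite set $\Theta=\{\theta\mid e_\theta\ne0\}$.

Let $n_i(s)$ count the stable factors at $\sigma_s$ that are shifts of $S_i$. By \eqref{eq:dm},
\[
\dot m=\sum\nolimits_i n_i(s)\bigl(r_i+o(1)\bigr)+O(1).
\]
Since $m$ is convex, $\dot m$ is bounded above as $s\to0$. So the $n_i$ are bounded. The same holds on the second ray. Thus $m$ and $m'$ both tend to $\sum_\theta|Z_0(e_\theta)|$.

Substituting \eqref{eq:dir} into \eqref{eq:dm} now gives
\[
\dot m=\re\sum\nolimits_\theta e^{-i\pi\theta}\,u\cdot e_\theta+\tfrac12\sum\nolimits_i r_i\,c_i(\sigma_s)+o(1),
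\]
where
\[
c_i(\sigma)=\sum\nolimits_j\cos\pi\bigl(\phi_j-\phi(S_i)\bigr)\,\chi(S_i,A_j).
\]
The terms in $u$ cancel between the two rays. So \eqref{eq:goal} follows once we show, for each $i$, that
\begin{equation}\label{eq:c}
\liminf_{s\to0}\bigl(c_i(\sigma_s)+c_i(\sigma'_s)\bigr)\ge0.
\end{equation}
Fix $i$ and drop it from the notation. By \eqref{eq:opp}, we may assume that $\varphi'\ge\varphi+1$. Put $V^n=\Hom^n(S,E)$ and $v=\sum_n\dim V^n$.

\smallskip
\emph{Step 2: a lower bound for $c$.}
There is a spectral sequence from $\bigoplus\Hom^n(S,A_j)$ to $V^*$. Give $\Hom^n(S,A_j)$ the real degree $d=n+\phi_j-\phi(S)\in[0,2]$. Then $c(\sigma)$ is the sum of $\cos\pi d$ over a homogeneous basis of the first page.

Each differential cancels generators in pairs, of degrees $d$ and $d'>d+1$. Such a pair contributes $\cos\pi d-\cos\pi(d'-1)>0$. So $c(\sigma)$ is at least the corresponding sum over the last page.

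Let $V^n_\psi(\sigma)$ be the image of $\Hom^n(S,E_{\ge\psi})$ in $V^n$. The number of generators of the last page with degree $\ge d$ is
\[
\nu_\sigma(d)=\sum\nolimits_n\dim V^n_{d-n+\phi(S)}(\sigma).
\]
Integrating by parts, we obtain
\begin{equation}\label{eq:parts}
c(\sigma)\ge v-\pi\int_0^1\bigl(\nu_\sigma(\xi)-\nu_\sigma(\xi+1)\bigr)\sin\pi\xi\,d\xi.
\end{equation}

\smallskip
\emph{Step 3: the filtration of $V^*$ does not depend on the ray.}
Fix $n$ and $\psi\notin\Theta$. Shrink $\cU$ so that no heavy factor has phase $\psi$. We claim that $V^n_\psi(\sigma)$ is constant on the connected set
\[
\{\sigma\in\widetilde\cU\mid 0<n+\psi-\phi(S)<2\}.
\]
The factor of $E$ of phase exactly $\psi$, if there is one, is a direct sum of shifts of the $S_j$. At a nearby point, $E_{\ge\psi}$ is the extension of $E_{>\psi}(\sigma)$ by a summand $T$ of that factor.

A shift $S[l]$ occurring in $T$ has $l=\psi-\phi(S)$. So $n+l=1$, and $\Hom^n(S,S[l])=0$. The other $S_j$ are orthogonal to $S$. Thus $\Hom^n(S,T)=0$, and the image in $V^n$ equals that of $\Hom^n(S,E_{>\psi}(\sigma))$. This proves the claim.

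Call the constant value $V^n_\psi$. It decreases as $\psi$ increases, because two thresholds less than $2$ apart can be compared at a single $\sigma$. So
\[
F(z)=\sum\nolimits_n\dim V^n_{z-n}
\]
is a non-increasing function with values in $[0,v]$, defined off a discrete set. For almost every $d\in(0,2)$, as $s\to0$,
\[
\nu_{\sigma_s}(d)\to F(\varphi+d),\qquad \nu_{\sigma'_s}(d)\to F(\varphi'+d).
\]
Since $\varphi'\ge\varphi+1$, we have $F(\varphi'+\xi)\le F(\varphi+\xi+1)$. Therefore
\[
F(\varphi+\xi)-F(\varphi+\xi+1)+F(\varphi'+\xi)-F(\varphi'+\xi+1)\le v.
\]
Add the inequalities \eqref{eq:parts} for the two rays and let $s\to0$. As $\pi\int_0^1\sin\pi\xi\,d\xi=2$, the right-hand side has limit at least $2v-2v=0$. This is \eqref{eq:c}.
\end{proof}

\section{Proofs of Theorems \ref{t:K3}, \ref{t:Enr} and \ref{t:all}}

\begin{proof}[Proof of Theorem \ref{t:K3}]
An element $\gamma\in\ker\mu$ acts trivially on cohomology, so it lies in $\pi_1(D^\circ)$. If $R=\emptyset$, this group is trivial. Assume that $R\ne\emptyset$ and $\gamma\ne1$.

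Lift $\gamma$ to a loop in $P^\circ$. Its graded monodromy is isotopic to a shift. So the stable objects at $\sigma$ and at $\gamma\sigma$ are the same, and their phases differ by a constant. Hence
\[
m_E(\gamma\sigma)=m_E(\sigma)\quad\text{for all $E$ and all }\sigma\in\widetilde D.
\]

Choose $\sigma$ such that no two non-proportional roots have the same phase. Then every root is simple. Join $\sigma$ to $\gamma\sigma\neq\sigma$ by a geodesic in $\widehat D$. Let $\dot Z=\dot x+i\dot y\neq0$ be its initial velocity, where $\dot x$ and $\dot y$ are orthogonal to $x$ and $y$.

Given $\delta\in R$, let $E$ be a $\sigma$-stable sphere of class $\delta$. By Proposition~\ref{p:convex}, $m_E$ is convex along the geodesic, and it has equal values at the two ends. So its initial derivative is $\le0$. Near $\sigma$ it equals $|Z(\delta)|$. Thus
\begin{equation}\label{eq:last}
(x\cdot w)(\dot x\cdot w)+(y\cdot w)(\dot y\cdot w)\le0
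\end{equation}
for every root $w$. By \eqref{eq:dense}, the inequality \eqref{eq:last} also holds for every null vector $w$.

Suppose that $\dot x\ne0$; the case $\dot y\ne0$ is symmetric. Let $f$ be the multiple of $\dot x$ with $f^2=-1$ and $\dot x\cdot f>0$. Then $w=x+f$ is null and violates \eqref{eq:last}. This contradiction shows that $\gamma=1$.
\end{proof}

For the other two theorems we need to vary the K\"ahler class.

\begin{lem}\label{l:open}
Let $\gamma$ be a loop in $D^\circ(\kappa)$ with trivial monodromy. If $(\gamma',\kappa')$ is sufficiently $C^1$-close to $(\gamma,\kappa)$, and $\gamma'$ consists of planes orthogonal to $\kappa'$, then $\gamma'$ is a loop in $D^\circ(\kappa')$ with trivial monodromy.
\end{lem}

\begin{proof}
For a positive $3$-plane, being orthogonal to no $(-2)$-class is an open condition. So $\gamma'$ lies in $D^\circ(\kappa')$.

Trivialize the symplectic fibration over $\gamma$ as $S^1\times(X,\omega)$. Ricci-flat forms depend smoothly on the periods and the K\"ahler class. So the fibration over $\gamma'$ is given by a loop of cohomologous forms on $X$, all close to $\omega$. This loop contracts linearly through cohomologous symplectic forms, and Moser's theorem applies.
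\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Enr}]
Let $X\to Y$ be the K3 cover, $\iota$ its involution, and $\kappa$ the pull-back of $[\omega]$. The invariant lattice of $\iota$ is $M_E=U(2)\oplus E_8(2)$, and the anti-invariant lattice is $N_E$. By hypothesis, $\kappa$ is orthogonal to no vector of square $-4$ in $M_E$.

We first check that $D^\circ(N_E)\subset D^\circ(\kappa)$. Let $\delta$ be a $(-2)$-class orthogonal to $\kappa$ and to a positive plane in $N_E\otimes\RR$. Then $\delta+\iota\delta\in M_E$ has square $-4+2\,\delta\cdot\iota\delta$, which is divisible by $4$. So $\delta\cdot\iota\delta$ is even. Also, $\delta$ and $\iota\delta$ span a negative definite lattice. Hence either $\delta\cdot\iota\delta=0$ or $\iota\delta=\pm\delta$.

In the first case $\delta+\iota\delta$ has square $-4$ and is orthogonal to $\kappa$, which is excluded. The lattice $M_E$ has no vector of square $-2$. So $\delta\in N_E$, and the inclusion follows. By the Torelli theorem, $\iota$ acts on the family over $D^\circ(N_E)$. The quotient is the family of Enriques surfaces that defines the monodromy.

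Suppose that a loop $\gamma$ has trivial monodromy on $Y$. Lifting the isotopy, its monodromy on $X$ is isotopic to the identity or to $\iota$. It acts trivially on $H^2(X)$, so it is trivial.

Choose $\kappa'\in M_E\otimes\RR$ near $\kappa$ and orthogonal to no non-zero vector of $M_E$. Its lattice of zero-area classes is $N_E$. By Lemma~\ref{l:open}, $\gamma$ has trivial monodromy for $\kappa'$.

In $N_E$, the component of a root in the summand $U$ has both coordinates odd. So any two roots have even product, and \eqref{eq:star} holds. By Theorem~\ref{t:K3}, $\gamma$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
The orthogonal complement of $N_0$ in $\kappa^\perp$ is negative definite. Scaling that component to zero keeps planes positive and does not change their products with $N_0$. So the space of positive planes in $\kappa^\perp$ orthogonal to no root of $N_0$ deformation retracts onto $D^\circ(N_0)$. The space $D^\circ(\kappa)$ is obtained from it by removing further divisors. Hence the projection induces a surjection
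\[
\rho\colon\pi_1(D^\circ(\kappa))\to\pi_1(D^\circ(N_0)).
\]

Let $\gamma$ have trivial monodromy. Choose an isometry $g$ of $H^2(X;\RR)$ that is close to the identity and fixes $N_0$ pointwise, such that $\kappa'=g\kappa$ has $N_0$ as its lattice of zero-area classes. By Lemma~\ref{l:open}, $g\gamma$ has trivial monodromy. In $D^\circ(\kappa')$, it is homotopic to its projection $\rho(\gamma)$. So $\rho(\gamma)=1$ by Theorem~\ref{t:K3}, and $\rho$ factors through $G$.

Finally, let $\kappa$ be integral. Then $N$ has signature $(2,19)$ and contains a root $\delta$. Let $N_0$ be the primitive sublattice spanned over $\mathbb Q$ by $\delta$ and a rational positive plane in $\delta^\perp\cap N_{\mathbb Q}$. It has signature $(2,1)$, so \eqref{eq:star} holds. The space $D^\circ(N_0)$ is a disc with an infinite discrete set removed, and its fundamental group is free of infinite rank.
\end{proof}

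\begin{remark}
In the last paragraph, $\delta$ can be any root, and $\rho$ sends a small loop around $\delta^\perp$ to a loop around a puncture. The monodromy of that small loop is a squared Dehn twist. So this twist has infinite order, and for the quartic we recover the result of \cite{Sm1}.
\end{remark}

\end{document}
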